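\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\title[Fano families with prescribed bad characteristics]
{Fano families with prescribed bad characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ol}{\overline}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
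\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Given a finite set $\Sigma$ of prime numbers, we construct a deformation family of complex Fano manifolds which has a smooth projective specialisation in characteristic $p$ precisely when $p\notin\Sigma$. We also show that a smooth complete intersection is defined over a number field if and only if its derived category embeds in that of the general member of some deformation family of Fano manifolds.
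\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the work of Iskovskikh and of Mori and Mukai, complex Fano threefolds fall into $105$ deformation families \cite{Isk}, \cite{MM}. Tanaka has recently shown that the same $105$ families occur in every positive characteristic \cite{Tan26}. Let us say that a deformation family $\cF$ of complex Fano manifolds {\em survives in characteristic $p$} if some member of $\cF$ has a smooth projective model with Fano special fibre over a discrete valuation ring $R\subset\C$ of residue characteristic $p$. Tanaka's results and the lifting theorem of \cite{KT} imply that every family of dimension three survives in every characteristic.

In higher dimension, a smooth Fano variety in characteristic $p$ can have properties which are impossible over $\C$ \cite{LR97}, \cite{Tot19}, \cite{WW26}. The opposite question is whether a complex family can be missing in characteristic $p$, and to our knowledge no example was known. A particular member can be missing, as the Mukai--Umemura threefold is in characteristics $2$ and $5$ \cite{IKTT}. The difficulty is to control all the members at once, since Fano manifolds have unobstructed deformations.

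Spreading out shows that a family survives in all but finitely many characteristics. We prove that this is the only restriction.

\begin{thm}[Theorem \ref{t primes}]\label{intro main}
Let $\Sigma$ be a finite set of prime numbers. Then there exists a deformation family $\cF$ of complex Fano manifolds such that
\begin{itemize}
\item $\cF$ survives in characteristic $p$ for every $p\notin\Sigma$, and
\item for $p\in\Sigma$, no member of $\cF$ has a smooth projective model over any discrete valuation ring $R\subset\C$ of residue characteristic $p$.
\end{itemize}
\end{thm}

In the second assertion, the ramification of $R$ is arbitrary and the special fibre is not required to be Fano.

The reason behind Theorem \ref{intro main} is that any smooth complete intersection over a number field can be placed in a Fano manifold so that it stays constant under all deformations. This gives the following analogue of Belyi's theorem. For analogues concerning varieties of general type, see \cite{EV07} and \cite{Jav17}.

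\begin{thm}[Theorem \ref{t belyi}]\label{intro belyi}
Let $Y\subset\P^n_{\C}$ be a smooth complete intersection of positive dimension. Then the following are equivalent.
\begin{enumerate}
\item $Y$ can be defined over a number field.
\item There is a deformation family $\cF$ of complex Fano manifolds whose general member $X$ admits a fully faithful functor $D^b(Y)\to D^b(X)$.
\end{enumerate}
In this case, $\cF$ can be chosen so that a Tate twist of the Chow motive of $Y$ is a direct summand of the motive of every member of $\cF$.
\end{thm}

For example, an elliptic curve over $\Q$ without complex multiplication gives a family of Fano manifolds in which no member has Hodge structure of CM type.

The dimensions of our examples are very large, and we do not try to reduce them. In particular, we do not decide whether every family of Fano fourfolds survives in every characteristic.

\subsection{Proof of Theorem \ref{intro belyi}}

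Kiem, Kim, Lee and Lee used the Cayley trick to embed $D^b(Y)$ in the derived category of some Fano manifold \cite{KKLL17}, and Jiang proved the corresponding statement for motives \cite{Jia}. The coefficients of the equations of $Y$ are coefficients of the equation of this Fano manifold, so $Y$ moves when the latter is deformed. We need a presentation of $Y$ that has no coefficients to deform.

We first rewrite the equations of $Y$ by means of polynomials, each of which is, up to a scalar, the only invariant of its multidegree for a product of special linear groups (Section \ref{s equations}). This is in the spirit of the encoding of arithmetic by incidence conditions, due to von Staudt and Mn\"ev (cf.\ \cite{Vak06}).

To obtain a Fano manifold, these equations must be sections of sufficiently positive line bundles, and such line bundles have many other sections. The main idea is to make all the other sections vanish on the locus that matters. We take a weighted hypersurface on which $\MO(1),\dots,\MO(h-1)$ have a common base point, and we adjoin some of our variables as roots of sections of high degree. Over the base point, only the invariant equations remain (Section \ref{s construction}). The use of roots is inspired by the covers of \cite{KV04}.

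An iteration of the construction of \cite{KKLL17} then yields a Fano manifold, and a depth argument going back to \cite{Sch71} shows that all its small deformations are of the same form (Sections \ref{s criteria} and \ref{s existence}).

\subsection{Proof of Theorem \ref{intro main}}

Let $\nu$ be the product of the primes in $\Sigma$. The construction works in every characteristic prime to $\nu$, and it allows $Y$ to move in a prescribed way. We take $Y$ to be the disjoint union of three elliptic curves $y^2+xy=x^3+\alpha_i$, subject to the relation $\alpha_0\alpha_1\alpha_2=-\nu$. If $p\nmid\nu$, then all three curves can be smooth in characteristic $p$. If $p\mid\nu$, then some $\alpha_i$ has positive valuation, and the corresponding curve prevents good reduction (Section \ref{s proofs}).

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item The letter $k$ denotes an algebraically closed field, of arbitrary characteristic unless we say otherwise. A {\em Fano manifold} over $k$ is a smooth connected projective variety $X$ with $-K_X$ ample.
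\item Line bundles are often written additively, and pullbacks are suppressed. We set $\P(\cE):=\Proj\Sym\cE$.
\item A section of a vector bundle of rank $r$ on a smooth $k$-scheme is {\em transversal} if its zero scheme is smooth of pure codimension $r$. A finite family of sections is transversal if their direct sum is.
\item A space of sections of $\cE$ {\em generates $1$-jets} if it surjects onto $\cE/\mathfrak m_\zeta^2\cE$ for every closed point $\zeta$.
\item Let $X$ and $Y$ be smooth projective, not necessarily connected, over a field $k$ of characteristic zero. We say that $X$ {\em hosts} $Y$ if there is a $k$-linear exact fully faithful functor $D^b(Y)\to D^b(X)$ and a Tate twist of the Chow motive of $Y$ is a direct summand of that of $X$. This relation is transitive, and it is preserved when $Y$ is replaced by a union of connected components.
\end{enumerate}

\subsection{Deformation families}

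Fano manifolds form an algebraic stack locally of finite type over $\Z$, whose fibre over $\Q$ is smooth \cite[Section 2, Lemma 2.5]{JL18}. A {\em deformation family} is a connected component $\cF$ of its base change to $\C$. By smoothness, $\cF$ is irreducible. The members defined over $\ol\Q$ are dense in $\cF$. A property holds for the {\em general member} of $\cF$ if it holds at all the geometric points of a non-empty open substack.

\begin{lem}\label{l Hilb}
Let $X\subset\P^n_\C$ be a member of a deformation family $\cF$, and let $\cF'\subset\cF$ be a non-empty open substack. Then $[X]$ lies on a unique irreducible component of the Hilbert scheme, and a dense open subset of this component parametrises members of $\cF'$.
\end{lem}

\begin{proof}
Kodaira--Nakano vanishing gives $H^1(\MO_X(1))=H^2(\MO_X)=H^2(T_X)=0$. By the Euler sequence, $H^1(T_{\P^n}|_X)=0$. Hence $H^1(N_{X/\P^n})=0$ and $H^0(N_{X/\P^n})\to H^1(T_X)$ is surjective. Thus, near $[X]$, the Hilbert scheme is smooth and so is its classifying morphism to $\cF$. The image of a neighbourhood of $[X]$ is therefore open, and it meets $\cF'$ because $\cF$ is irreducible.
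\end{proof}

\section{General criteria}\label{s criteria}

\subsection{The iterated Cayley trick}\label{ss Cayley}

\begin{lem}\label{l Cayley}
Let $F$ be smooth and projective over $k$. Let $Z$ be the zero scheme of a transversal section $\varphi$ of a vector bundle $\cE$ on $F$ of rank at least two. Then the corresponding section of $\MO_{\P(\cE)}(1)$ defines a smooth divisor $X\subset\P(\cE)$. In characteristic zero, $X$ hosts $Z$.
\end{lem}

\begin{proof}
Locally, $X=\{\sum v_i\varphi_i=0\}$. At a singular point, all the $\varphi_i$ vanish and $\sum v_i\,d\varphi_i=0$, which contradicts transversality. The assertion on derived categories is \cite[Proposition 2.10]{Orl06}, and the one on motives is proved in \cite[Subsection 3.1]{Jia}.
\end{proof}

Let $\Pi$ be a scheme. For $0\le j\le3$, let $\cL_j$ be a finite family of at least two line bundles on $\Pi$, with repetitions allowed. We say that the members of $\cL_j$ have {\em level} $j$. The {\em Cayley tower} $F_0\to F_1\to F_2\to F_3\to F_4:=\Pi$ is defined by $F_j:=\P(\cE_j)$ and $\xi_j:=\MO_{F_j}(1)$, where
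\[
\cE_3:=\bigoplus_{L\in\cL_3}L,\qquad
\cE_j:=\xi_{j+1}\oplus\bigoplus_{L\in\cL_j}L\quad(j\le2).
\]
The fibre coordinates of $F_j$ are sections $v_L$ of $\xi_j-L$ and, for $j\le 2$, a section $v_j$ of $\xi_j-\xi_{j+1}$. Given a section $\varphi_L$ of each $L$, we obtain sections $w_j$ of $\xi_j$ by setting
\begin{equation}\label{e w}
w_3:=\sum_{L\in\cL_3}v_L\varphi_L,\qquad
w_j:=v_jw_{j+1}+\sum_{L\in\cL_j}v_L\varphi_L\quad(j\le2).
\end{equation}

\begin{prop}\label{p Cayley}
Assume that $\Pi$ is smooth and projective over $k$ and that, for every $j$, the sections $\varphi_L$ of level at most $j$ are transversal. Let $Z_j\subset\Pi$ be their zero scheme and set $X:=\{w_0=0\}\subset F_0$. Then the following hold.
\begin{enumerate}
\item $X$ is a smooth divisor. In characteristic zero, $X$ hosts $Z_3$.
\item Let $H_0,\dots,H_3$ be nef line bundles on $\Pi$ and set $A_j:=H_0+\dots+H_j$. Assume that $\Pi$ is connected, that $L-A_j$ is nef for every $L\in\cL_j$, and that
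\[
\Theta:=-K_\Pi-A_3-\sum_{j=0}^3\sum_{L\in\cL_j}(L-A_j)
\]
is ample. Then $X$ is a Fano manifold.
\end{enumerate}
\end{prop}

\begin{proof}
Set $Z_{-1}:=\Pi$ and $X_4:=Z_3$. For $j\le3$, let $X_j$ be the zero scheme of $w_j$ in $F_j\times_\Pi Z_{j-1}$, so that $X_0=X$. The section of $\cE_j$ which defines $w_j$ has zero scheme $X_{j+1}$ on the smooth scheme $F_{j+1}\times_\Pi Z_{j-1}$. It is transversal there if $j=3$, or if $X_{j+1}$ is a smooth divisor in $F_{j+1}\times_\Pi Z_j$. Hence (1) follows from Lemma \ref{l Cayley} by descending induction on $j$.

We now prove (2). The fibres of $X\to F_1$ are projective spaces, so $X$ is connected. Set $\eta_j:=\xi_j-A_j$, which is the tautological class of $\P(\cE_j(-A_j))$. The summands of $\cE_j(-A_j)$ are the $L-A_j$ and, for $j\le2$, the class $\eta_{j+1}+H_{j+1}$. By descending induction, every $\eta_j$ is nef. We have $-K_{F_j/F_{j+1}}=(\rk\cE_j)\eta_j-c_1(\cE_j(-A_j))$. Summing over $j$ and subtracting $\xi_0=\eta_0+H_0$, we get
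\[
-K_{F_0}-\xi_0=\Theta+\sum_{j=0}^3(\rk\cE_j-1)\eta_j.
\]
The sum of a nef and relatively ample class and the pullback of an ample class is ample. Applying this four times, we see that the right hand side is ample. So is $-K_X$, by adjunction.
\end{proof}

\subsection{Completeness of equivariant linear systems}

\begin{prop}\label{p complete}
Let $\bG$ be a reductive group over $\C$, and let $\bA$ and $\bB$ be representations of $\bG$. Let $\bA^\circ\subset\bA$ be an invariant open subset which is a $\bG$-torsor over a smooth variety $\cU$. Let $\pi\colon\bA\to\bB$ be an equivariant polynomial map. Assume that
\begin{enumerate}
\item the induced section on $\cU$ is transversal and has projective zero scheme $X$, and
\item $\pi^{-1}(0)\setminus\bA^\circ$ has codimension at least $\dim\bB+4$ in $\bA$.
\end{enumerate}
Then the Kodaira--Spencer map from the space of equivariant polynomial maps $\bA\to\bB$ to $H^1(X,T_X)$ is surjective.
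\end{prop}

\begin{proof}
Set $\widehat X:=\pi^{-1}(0)$ and $\widehat X^\circ:=\widehat X\cap\bA^\circ$. By (1) and (2), $\widehat X$ is a complete intersection, hence Cohen--Macaulay, and the complement of $\widehat X^\circ$ has codimension at least four in it. By local cohomology,
\[
H^0(\widehat X^\circ,\MO)=\C[\widehat X],\qquad
H^1(\widehat X^\circ,\MO)=H^2(\widehat X^\circ,\MO)=0.
\]
For a representation $W$, let $W_X$ be the associated vector bundle on $X$. Since $\bG$ is reductive, $H^i(X,W_X)=(H^i(\widehat X^\circ,\MO)\otimes W)^{\bG}$. Thus $H^1(W_X)=H^2(W_X)=0$, and every section of $W_X$ comes from an equivariant polynomial map $\bA\to W$. The exact sequence
\[
0\to(\operatorname{Lie}\bG)_X\to\bA_X\to T_\cU|_X\to0
\]
gives $H^1(T_\cU|_X)=0$. Hence $H^0(N_{X/\cU})\to H^1(T_X)$ is surjective. As $N_{X/\cU}=\bB_X$, the assertion follows.
\end{proof}

\section{Equations without coefficients}\label{s equations}

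\begin{nota}\label{n data}
Fix integers $m\ge1$ and $1\le c\le n$. Fix a nonzero form $f_0\in\Z[T_0,\dots,T_m]$ of degree $a_0\ge1$, and bihomogeneous forms
\[
f_1,\dots,f_c\in\Z[T_0,\dots,T_m;X_0,\dots,X_n]
\]
of bidegrees $(a_i,d_i)$ with $a_i,d_i\ge1$. Set $d_0:=0$. For a line $\ell\subset\P^m_k$, set
\[
Y_\ell:=\{f_0=f_1=\dots=f_c=0\}\subset\ell\times\P^n_k.
\]
We call $\ell$ {\em admissible} if $f_0$ is transversal on $\ell$ and $(f_0,\dots,f_c)$ is transversal on $\ell\times\P^n_k$. This is an open condition on $\ell$. If it holds, then $Y_\ell$ is a disjoint union of $a_0$ smooth complete intersections in $\P^n_k$.
\end{nota}

We keep Notation \ref{n data} until the end of Section \ref{s existence}.

\subsection{Standard equations}

Fix $a>\max a_i$ and $d>\max d_i$. With new variables $T'_i$ and $X'_i$, set
\[
\Phi:=\sum_{i=0}^c(T'_i)^{a-a_i}(X'_i)^{d-d_i}f_i+\lambda T_0^aX_0^d,
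\]
where $\lambda\in\Z$ is chosen so that the coefficients of $\Phi$ have sum zero. We can then write $\Phi=\sum_{j=1}^J(-1)^j\mu_j$, where $J\ge2$ and the $\mu_j$ are monomials of bidegree $(a,d)$, not necessarily distinct. Let $V_1,V_2,V_3$ be the vector spaces with the following coordinates:
\[
V_1:\ W,W_0,\dots,W_J,\qquad
V_2:\ T_0,\dots,T_m,T'_0,\dots,T'_c,
\]
\[
V_3:\ X_0,\dots,X_n,X'_0,\dots,X'_c.
\]
Set $r_j:=\dim V_j$. Let $M:=\Sym^2V_1^\vee\otimes\Sym^aV_2^\vee\otimes\Sym^dV_3^\vee$ be the space of forms of tridegree $(2,a,d)$ on $V_1\oplus V_2\oplus V_3$. It contains the element
\[
t_0:=W^2\Phi-\sum_{j=1}^J(-1)^jW_{j-1}W_j\,\mu_j,
\]
which is nonzero in every characteristic.

A {\em frame} consists of $r_j+1$ vectors in each $V_j$: a vector $e_C$ for each coordinate $C$ of $V_j$, and one further vector $\varepsilon_j$. It is {\em non-degenerate} if, for each $j$, any $r_j$ of these vectors form a basis. In the {\em standard frame}, the $e_C$ are the basis dual to the coordinates and $\varepsilon_j$ is their sum in $V_j$. Any non-degenerate frame becomes the standard one after applying an element of $\prod\GL(V_j)$ and rescaling its vectors.

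Let $t\in M$, and let $v_1,\dots,v_l$ be vectors, each lying in one of the $V_j$. We denote by $t[v_1^{\alpha_1}\cdots v_l^{\alpha_l}]$ the coefficient of $\lambda_1^{\alpha_1}\cdots\lambda_l^{\alpha_l}$ in $t(\lambda_1v_1+\dots+\lambda_lv_l)$. For a monomial $\mu=\prod C^{\alpha_C}$, we abbreviate $\prod e_C^{\alpha_C}$ to $e^\mu$.

\begin{dfn}\label{d standard}
The {\em standard equations} are the following polynomial functions of a frame and of $(t,s,x)\in M\times V_2\times V_3$:
\begin{enumerate}
\item[(A)] $t[e^\mu]$, for each monomial $\mu\in M$ which is not divisible by $W^2$ and is different from all the $W_{j-1}W_j\mu_j$;
\item[(B)] $t[e_{W_j}\,\varepsilon_1\,\varepsilon_2^a\,\varepsilon_3^d]$, for $1\le j\le J-1$;
\item[(C)] $t[\varepsilon_1^2\,e^\mu]$, for each monomial $\mu$ of bidegree $(a,d)$ on $V_2\oplus V_3$;
\item[(D)] $g_i:=t[e_W^2\ s^{a_i}e_{T'_i}^{a-a_i}\ x^{d_i}e_{X'_i}^{d-d_i}]$, for $0\le i\le c$.
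\end{enumerate}
The equations (A)--(C) have {\em level} $1$, the equation $g_0$ has level $2$, and $g_1,\dots,g_c$ have level $3$.
\end{dfn}

Each standard equation has integer coefficients, is invariant under $\prod\GL(V_j)$, and is homogeneous in each of $t$, $s$, $x$ and the frame vectors.

\begin{lem}\label{l standard}
The following hold.
\begin{enumerate}
\item There are $\dim M-1$ standard equations of level $1$. For the standard frame over any $k$, their space of solutions is $kt_0$.
\item For the standard frame and $t=t_0$, we have $g_i=f_i(s,x)$.
\item In characteristic zero, each standard equation spans the space of $\prod\SL(V_j)$-invariant polynomials of its multidegree.
\end{enumerate}
\end{lem}

\begin{proof}
Let $l$ be the number of monomials of bidegree $(a,d)$. The numbers of equations in (A), (B), (C) are $\dim M-l-J$, $J-1$, and $l$. For the standard frame, (A) says that
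\[
t=W^2\Phi'+\sum_{j=1}^J\lambda_jW_{j-1}W_j\mu_j
\]
for a form $\Phi'$ and scalars $\lambda_j$. Then (B) says that $\lambda_j+\lambda_{j+1}=0$, and (C) says that $\Phi'+\sum\lambda_j\mu_j=0$. Together they are equivalent to $t=\lambda_1t_0$. This proves (1).

Substituting $e_W$ into $t_0$ leaves $\Phi$. The variable $T'_i$ occurs only in the $i$-th summand of $\Phi$, where $T'_i$ and $X'_i$ have exponents exactly $a-a_i>0$ and $d-d_i$. This proves (2).

A standard equation is linear in $t$, and its degrees in the vectors lying in $V_1$, $V_2$, $V_3$ add up to $2$, $a$, $d$, respectively. By Pieri's rule, $\Sym^{\alpha_1+\dots+\alpha_l}V$ occurs exactly once in $\bigotimes_i\Sym^{\alpha_i}V$. This proves (3).
\end{proof}

\subsection{Auxiliary equations}\label{ss aux}

Fix an integer $N_1\ge5$. Let $P_1,P_2,P_3$ be the projective spaces of lines in $M\oplus k^{N_1}$, $V_2\oplus k^{N_1}$, $V_3\oplus k^{N_1}$, with coordinates $(t,t')$, $(s,s')$, $(x,x')$. Set
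\[
n_1:=N_1,\qquad n_2:=\dim P_2-1,\qquad n_3:=\dim P_3-n.
\]
Note that $n_j\ge N_1$. A system of {\em auxiliary equations} consists of $n_j$ multilinear forms on $P_1\times\dots\times P_j$ for each $j\in\{1,2,3\}$. These $n_j$ forms have level $j$.

Fix a non-degenerate frame. Let $\Lambda_2\subset P_2$ be the linear subspace on which $s$ lies in the span of the $e_{T'_i}$. Let $\Lambda_3\subset P_3$ be the one on which $x$ lies in the span of the $e_{X'_i}$. Let $Z_j\subset P_1\times P_2\times P_3$ be the zero scheme of the standard and auxiliary equations of level at most $j$. We consider the following conditions.
\begin{enumerate}
\item[(i)] For $j=1,2,3$, the equations of level at most $j$ are transversal.
\item[(ii)] For $j=2,3$, the auxiliary equations of level $j$ have no common zero on $Z_{j-1}\cap\operatorname{pr}_j^{-1}(\Lambda_j)$.
\end{enumerate}

\begin{lem}\label{l fibre}
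The following hold.
\begin{enumerate}
\item If {\rm (i)} and {\rm (ii)} hold, then $Z_3\simeq Y_\ell$ for some admissible line $\ell$.
\item If there is an admissible line over $k$, then {\rm (i)} and {\rm (ii)} hold for a general system of auxiliary equations.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the frame is standard. Then $\Lambda_2$ and $\Lambda_3$ are the centres of the projections $P_2\dashrightarrow\P^m$ and $P_3\dashrightarrow\P^n$ given by the $T_i$ and the $X_i$.

Assume (i) and (ii). By Lemma \ref{l standard}(1), the equations of level $1$ define a single point $(t,t')\in P_1$ with $t\in kt_0$. Over this point, the auxiliary equations of level $2$ define a linear subspace of $P_2$ of positive dimension. By (i), it is a line on which $g_0$ is transversal. In particular, $t\ne0$. By (ii), this line projects isomorphically onto a line $\ell\subset\P^m$. Over each zero of $g_0$, the auxiliary equations of level $3$ define a linear subspace of $P_3$ of dimension at least $n$. By (ii), it projects isomorphically onto $\P^n$. Now (1) follows from (i) and Lemma \ref{l standard}(2).

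We now prove (2). The conditions are open, so it suffices to find one system that satisfies them. General auxiliary equations of level $1$ give a single point with $t\neq0$. General ones of level $2$ give a line which misses $\Lambda_2$ and projects onto a general, hence admissible, line. Over each of the finitely many zeros of $g_0$, general ones of level $3$ give an $n$-plane which misses $\Lambda_3$. Then (i) and (ii) hold by Lemma \ref{l standard}(2).
\end{proof}

\section{The parameter space}\label{s construction}

\subsection{The ambient space}

Fix an integer $\nu\ge2$. From now on we number the vectors of a frame as $e_1,\dots,e_r$, where $e_i$ lies in $V_{j(i)}$. We add a scalar variable $e_0$. Set
\[
D:=a+d+3,\qquad \omega_i:=(D+1)^{r+1}+(D+1)^i\quad(0\le i\le r),\qquad h:=D\omega_r+1,
\]
and let $q$ be a power of $\nu$ with $q\ge h^2$. For a standard equation $g$, the polynomial $e_0g$ has total degree at most $D$ in $e_0,\dots,e_r$. Let $\omega(g)$ be its weight when $e_i$ has weight $\omega_i$. Then $0<\omega(g)<h$.

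\begin{lem}\label{l digits}
Let $\alpha_i$ and $\beta_i$ be non-negative integers such that $\sum\alpha_i\le D$ and $\sum\alpha_i\omega_i=\sum\beta_i\omega_i$. Then $\alpha_i=\beta_i$ for every $i$.
\end{lem}

\begin{proof}
The common value is at most $D\omega_r<(D+1)^{r+2}$, so $\sum\beta_i\le D$. Hence both $\alpha_i$ and $\beta_i$ are the $i$-th digit of this value in base $D+1$.
\end{proof}

The construction depends on three large integers $N_1,N_2,N_3$, chosen in this order. The conditions on them are $N_1\ge5$, the inequalities (\ref{e large}), and those in Step \ref{s5} of Section \ref{s existence}. None of them depends on the characteristic. All the spaces below are defined over $\Z$.

Let $\Gr$ be the product of the three Grassmannians of quotients $\MO^{N_2}\to Q_j$ of rank $r_j$. Set $\MO(1):=\bigotimes\det Q_j$ and $\cV_j:=Q_j(1)$. Let
\[
\P^\circ:=\{u\ne0\}\cup\{yz\neq0\}\subset\P(1^{N_3},h,h+1),
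\]
where $u=(u_1,\dots,u_{N_3})$, $y$, $z$ are the coordinates of weights $1$, $h$, $h+1$. The group $\bG_m$ acts freely over $\P^\circ$. On $\Gr\times\P^\circ$, we write $\MO(\alpha;\beta):=\MO(\alpha)\boxtimes\MO(\beta)$ and set
\[
E_0:=\MO(2D;\omega_0),\qquad E_i:=\cV_{j(i)}\otimes\MO(0;\omega_i)\quad(1\le i\le r),\qquad E:=\bigoplus_{i=0}^rE_i.
\]
Let $\cU_0$ be the total space of $E$, with tautological sections $e_0,\dots,e_r$. It is an open subset of the weighted projective bundle $\ol\cU_0\to\Gr$ with fibre coordinates $u,y,z,e_0,\dots,e_r$. Set $\rho:=\sum_i\rk\Sym^qE_i$, which does not depend on $N_1,N_2,N_3$. We require
\begin{equation}\label{e large}
N_2-r_j+1\ge\rho+6\quad(j=1,2,3),\qquad N_3\ge\rho+6.
\end{equation}
In particular, $\dim\Gr\geq\rho$ and $N_0:=\dim\Gr+\rk E-\rho\ge2$.

Let $\cM$ be the vector bundle on $\Gr$ formed from the $\cV_j$ as $M$ is formed from the $V_j$. Set
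\[
\cK_1:=\cM(-2)\oplus\MO^{N_1},\qquad
\cK_2:=\cV_2(-2)\oplus\MO^{N_1},\qquad
\cK_3:=\cV_3(-2)\oplus\MO^{N_1}.
\]
Each $\cK_j^\vee$ is globally generated, because $\cV_j^\vee(2)=Q_j^\vee(1)$ and $\cM^\vee$ is a tensor product of divided powers of the $\cV_j$. Let $\cU_1$ be the fibre product of the three bundles $\P(\cK_j^\vee)$ over $\cU_0$, and let $H_1,H_2,H_3$ be their tautological classes. The fibres of $\cU_1\to\cU_0$ are the products $P_1\times P_2\times P_3$ of Subsection \ref{ss aux}. Set $H_0:=\MO(1;1)$.

Let $g$ be a standard equation of degrees $\alpha$ and $\beta$ in $s$ and $x$. Since $g$ is invariant and multihomogeneous, $e_0g$ is a section on $\cU_1$ of
\begin{equation}\label{e Lg}
L_g:=\MO\bigl(2D-2(1+\alpha+\beta);\ \omega(g)\bigr)+H_1+\alpha H_2+\beta H_3.
\end{equation}
Note that $1+\alpha+\beta<D$. We define families of line bundles on $\cU_1$ as follows.
\begin{itemize}
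\item $\cL_0$ consists of $N_3$ copies of $\MO(1;1)$ and $N_0$ copies of $\MO(1;q)$.
\item For $j\ge1$, $\cL_j$ consists of the $L_g$ for the standard equations $g$ of level $j$, together with $n_j$ copies of $\MO(1;q)+H_1+\dots+H_j$. We call the latter members, and their sections, {\em auxiliary}.
\end{itemize}
Let $\cU:=F_0$ be the top of the Cayley tower over $\cU_1$ defined by these families.

\subsection{Equations and good parameters}\label{ss parameter}

By construction, $\cU$ is the quotient of an open subset $\bA^\circ$ of a representation $\bA=\bA_0\oplus\bA_1$ by a free action of
\[
\bG:=\GL_{r_1}\times\GL_{r_2}\times\GL_{r_3}\times\bG_m^8.
\]
The coordinates of $\bA_0$ are three matrices of sizes $r_j\times N_2$, together with $u,y,z,e_0,\dots,e_r$. The coordinates of $\bA_1$ form seven blocks, each of size at least five: $(t,t')$, $(s,s')$, $(x,x')$, and the fibre coordinates of the four steps of the Cayley tower. Let $\bA_0^\circ\subset\bA_0$ be the open subset on which the three matrices are surjective and $(u,yz)\ne0$. By (\ref{e large}),
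\begin{equation}\label{e codim}
\operatorname{codim}(\bA_0\setminus\bA_0^\circ,\ \bA_0)\ge\rho+6.
\end{equation}
The subset $\bA^\circ\subset\bA_0^\circ\times\bA_1$ is defined by requiring each of the seven blocks to be nonzero.

The vector bundle
\[
\MO(0;h(h+1))\oplus\bigoplus_{i=0}^r\Sym^qE_i\oplus\xi_0
\]
is associated with a representation $\bB$ of dimension $\rho+2$. Let $\cP$ be the affine space over $\Z$ attached to the module of {\em all} equivariant polynomial maps $\bA\to\bB$ over $\Z$. This module has finite rank, because some central one-parameter subgroup has positive weights on all of $\bA$. In characteristic zero, $\cP(k)$ is the space of all equivariant polynomial maps over $k$.

Let $\pi\in\cP(k)$. We call its components other than the last one the {\em base equations}. They have degree zero with respect to $\xi_0,\dots,\xi_3,H_1,H_2,H_3$, so they involve only $\bA_0$. Comparing successively the degrees with respect to $\xi_0,\dots,\xi_3$, we see that the Cayley coordinates enter each monomial of the last component through a product $v_0\cdots v_{j-1}v_L$ with $L\in\cL_j$. Hence the last component is the section $w_0$ of (\ref{e w}), for uniquely determined polynomial sections $\varphi_L$ on $\cU_1$. The $N_3$ sections of $\MO(1;1)$ among them have weight one, and so they have the form
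\[
\sum_{j=1}^{N_3}\theta_{ij}u_j\qquad(1\le i\le N_3),\qquad\theta_{ij}\in H^0(\Gr,\MO(1)).
\]

Let $S_\pi\subset\cU_0$ be the zero scheme of the base equations, and let $\Pi_\pi\subset\cU_1$ be its inverse image. Let $\Gamma_\pi\subset S_\pi$ be the zero scheme of the equations of level $0$. Finally, let $X_\pi\subset\cU$ be the zero scheme of $\pi$. It is the hypersurface $\{w_0=0\}$ in the Cayley tower over $\Pi_\pi$.

\begin{dfn}\label{d good}
We call $\pi\in\cP(k)$ {\em good} if the following hold.
\begin{enumerate}
\item[(a)] The base equations have no common zero on $\ol\cU_0\setminus\cU_0$ and are transversal on $\cU_0$. Thus $S_\pi$ is smooth and projective of dimension $N_0+N_3$.
\item[(b)] The equations of level $0$ are transversal on $S_\pi$. Thus $\Gamma_\pi$ is finite and reduced.
\item[(c)] At every $\zeta\in\Gamma_\pi$, we have $e_0\neq0$ and the frame is non-degenerate. Moreover, the equations of positive level satisfy (i) and (ii) of Subsection \ref{ss aux} on the fibre over $\zeta$, with $\varphi_{L_g}$ in place of $g$.
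\item[(d)] $\det(\theta_{ij})$ is nonzero at some point of $\Gamma_\pi$.
\item[(e)] $X_\pi$ is a Fano manifold.
\end{enumerate}
\end{dfn}

Under (a)--(c), Proposition \ref{p Cayley}(1) applies to $\Pi_\pi$ and the $\varphi_L$.

\begin{lem}\label{l open}
The good parameters are the geometric points of an open subscheme $\cP^\circ\subset\cP$. The $X_\pi$ form a smooth projective family over $\cP^\circ$.
\end{lem}

\begin{proof}
Since $\ol\cU_0$ is proper over $\Z$, (a) is an open condition, and the $S_\pi$ and $\Pi_\pi$ form smooth proper families where it holds. The conditions in (b) and (c) successively remove images of closed subsets of proper schemes. After that, the $\Gamma_\pi$ form a finite \'etale family, so (d) is open. The $X_\pi$ then form a smooth proper family by Proposition \ref{p Cayley}(1), so (e) is open. The relative anticanonical bundle gives projectivity.
\end{proof}

\subsection{The fibre over the base locus}

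\begin{lem}\label{l key}
Assume that $k$ has characteristic zero. For every $\pi\in\cP(k)$ and every standard equation $g$, the polynomial $\varphi_{L_g}|_{u=0}$ is a scalar multiple of $e_0g$.
\end{lem}

\begin{proof}
Consider a monomial of $\varphi_{L_g}|_{u=0}$. For the factor $\bG_m$ that defines $\P^\circ$, it has weight $\omega(g)<h$. The only coordinates of nonzero weight on $\cU_1$ are $u$, $y$, $z$ and the $e_i$. Hence the monomial does not involve $y$ or $z$. By Lemma \ref{l digits}, it has the same degree as $e_0g$ in each $e_i$. It also has the same degree as $e_0g$ in each of the blocks $(t,t')$, $(s,s')$, $(x,x')$.

Now consider the diagonal subgroup of scalars in $\prod\GL_{r_j}$. The entries of the three matrices have weight $1$, the coordinates $t',s',x'$ have weight $0$, and $t,s,x$ have negative weights. Our monomial has the same weight as $e_0g$, which involves neither the matrices nor $t',s',x'$. Given the degrees found above, any occurrence of these coordinates would make the weight strictly larger. Hence they do not occur.

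Therefore $\varphi_{L_g}|_{u=0}$ is $e_0$ times a polynomial in the frame and $t,s,x$ with the same multidegree as $g$. It is invariant under $\prod\SL_{r_j}$, and we conclude by Lemma \ref{l standard}(3).
\end{proof}

\begin{prop}\label{p host}
Assume that $k$ has characteristic zero and let $\pi\in\cP^\circ(k)$. Then $X_\pi$ hosts $Y_\ell$ for some admissible line $\ell\subset\P^m_k$.
\end{prop}

\begin{proof}
Take a point $\zeta\in\Gamma_\pi$ at which $\det(\theta_{ij})\ne0$. Then $u(\zeta)=0$. By Lemma \ref{l key}, each $\varphi_{L_g}$ restricts to a multiple of $g$ on the fibre over $\zeta$. The equations of all levels have a common zero on this fibre, because there are at most $\dim P_j$ equations of level $j$. Hence transversality forces each of these multiples to be nonzero.

By Lemma \ref{l fibre}(1), the fibre of $Z_3\subset\Pi_\pi$ over $\zeta$ is isomorphic to $Y_\ell$ for an admissible line $\ell$. It is a union of connected components of $Z_3$, since $\Gamma_\pi$ is finite and reduced. The assertion now follows from Proposition \ref{p Cayley}(1).
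\end{proof}

\section{Existence and completeness}\label{s existence}

\subsection{Existence of good parameters}

\begin{prop}\label{p exist}
Assume that $\nu$ is invertible in $k$ and that there is an admissible line over $k$. Then $\cP^\circ(k)\ne\emptyset$.
\end{prop}

\begin{proof}
We only use $k$-linear combinations of sections built from the monomials in $u,y,z$, the Pl\"ucker coordinates, the surjections $\MO^{N_2}\to Q_j$, and the tautological sections. These are given by equivariant polynomials with integer coefficients, so the resulting equations define a point $\pi\in\cP(k)$. Let $\Delta\subset\cU_0$ be the closed subset on which $e_0=0$ or the frame is degenerate.

\begin{step}\label{s1}
A general hypersurface $B\subset\P(1^{N_3},h,h+1)$ of degree $h(h+1)$ is smooth and contained in $\P^\circ$. The scheme $B\cap\{u=0\}$ is a reduced point $b$. For $l\ge h^2$, the monomials of degree $l$ generate $1$-jets on $B$.
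\end{step}

\begin{proof}[Proof of Step \ref{s1}]
On $\{u_i\ne0\}$, the monomials of any degree at least $h+1$ generate $1$-jets, so $B$ is smooth there. The coefficients of $y^{h+1}$ and $z^h$ are nonzero, so $B\subset\P^\circ$. The curve $\P^\circ\cap\{u=0\}$ has the coordinate $y^{h+1}/z^h$, in which the equation of $B$ is linear. Hence $B\cap\{u=0\}$ is a reduced point $b$, and $B$ is smooth at $b$ with local coordinates given by the $u_i$. If $l\ge h^2$, then there are monomials in $y,z$ of degree $l$ and of degree $l-1$. The former, and the products of the latter with the $u_i$, generate $1$-jets at $b$.
\end{proof}

Take general sections $\gamma_i$ of $\Sym^qE_i$ on $\Gr\times B$. As base equations we take the equation of $B$ and
\[
e_i^q-\gamma_i\qquad(0\le i\le r).
\]
Let $S$ be their zero scheme and set $S_b:=S\cap\{u=0\}$.

\begin{step}\label{s2}
Condition {\rm (a)} holds, and $S$ is connected. The scheme $S_b$ is non-empty and smooth of dimension $N_0$. The set $\Delta$ is nowhere dense in $S$ and in $S_b$. The morphism $S\to\Gr\times B$ is finite, and it is unramified outside $\Delta$.
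\end{step}

\begin{proof}[Proof of Step \ref{s2}]
If $u=yz=0$ at a common zero, then $y=z=0$, hence $\gamma_i=0$ and $e_i=0$ for all $i$. So there is no common zero on $\ol\cU_0\setminus\cU_0$. Each coordinate of $e_i$ satisfies a monic equation, so $S\to\Gr\times B$ is finite. Since $q$ is invertible in $k$, the derivative $v\mapsto qe^{q-1}v$ of $e\mapsto e^q$ is injective if $e\ne0$. It is zero if $e=0$. In particular, the morphism is unramified outside $\Delta$.

Let $G$ be either $\Gr\times B$ or $\Gr\times\{b\}$. We have $\Sym^qE_0=\MO(2Dq;q\omega_0)$ and $\Sym^qE_i=\Sym^qQ_{j(i)}\otimes\MO(q;q\omega_i)$ for $i\geq 1$. By Step \ref{s1}, the tuples $\gamma=(\gamma_i)$ generate $1$-jets on $G$.

Fix a point of the total space of $E|_G$, and let $\rho'$ be the sum of the ranks of those $E_i$ for which $e_i\ne0$ there. The points with a given $\rho'$ form a set of dimension $\dim G+\rho'$. The derivative of the equations along the fibre has rank $\rho'$. So the point is a non-transversal zero exactly when $\gamma$ takes a prescribed value and $d\gamma$ fails to surject onto a certain space of dimension $\rho-\rho'$. This is impossible if $\rho'=\rho$. Otherwise it is a condition on $\gamma$ of codimension
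\[
\rho+\bigl(\dim G-(\rho-\rho')+1\bigr)=\dim G+\rho'+1.
\]
Hence, for general $\gamma$, both $S$ and $S_b$ are smooth of the expected dimension. Vanishing at a given point imposes $\rho$ conditions on $\gamma$, and $\Delta$ is a proper closed subset of the total space of $E|_G$. Hence $\Delta$ meets $S$ and $S_b$ in subsets of smaller dimension.

Fix coordinates $(0,y,z)$ of $b$. Then $S_b$ is defined by $\rho$ equations in the three matrices and the $e_i$, all vanishing at the origin. By (\ref{e large}), their zero locus contains a point where the three matrices are surjective. Thus $S_b\ne\emptyset$.

Finally, let $\widehat S\subset\bA_0$ be the zero scheme of the base equations. By (\ref{e codim}), it is a complete intersection and $\widehat S\setminus\bA_0^\circ$ has codimension at least two in it. Hence the ring of functions on $\widehat S\cap\bA_0^\circ$ is $k[\widehat S]$. This is a non-negatively graded ring with degree zero part $k$, so it has no nontrivial idempotent. Thus $S$ is connected.
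\end{proof}

\begin{step}\label{s3}
For general equations of level $0$, conditions {\rm (b)} and {\rm (d)} hold and $\Gamma_\pi\cap\Delta=\emptyset$.
\end{step}

\begin{proof}[Proof of Step \ref{s3}]
There are $\dim S$ equations, and their linear systems have no base point on $S\setminus S_b$. The pairs consisting of a point of $S\setminus S_b$ and a tuple of equations vanishing at it form a vector bundle over $S\setminus S_b$. Its total space has the same dimension as the space of tuples.

Let $\zeta\in S\setminus(S_b\cup\Delta)$. By Steps \ref{s1} and \ref{s2}, the sections of $\MO(1;q)$ generate $1$-jets at $\zeta$. The projection $\Gr\times\{u\neq0\}\to\Gr\times\P^{N_3-1}$ is smooth of relative dimension two. Hence the differentials of the sections of $\MO(1;1)$ vanishing at $\zeta$ span a space of dimension at least $\dim S-2\ge N_3$. Therefore some tuple vanishes transversally at $\zeta$. It follows that the pairs for which the point lies in $\Delta$, or is a non-transversal zero, form a nowhere dense closed subset. This subset does not dominate the space of tuples. Thus a general tuple has only transversal zeros on $S\setminus S_b$, and none of them is in $\Delta$.

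The same count on $S_b$ shows that $N_0$ general sections of $\MO(1;q)$ cut out a finite reduced subscheme of $S_b\setminus\Delta$. It is non-empty, as $\MO(1;q)$ is ample. For general $\theta_{ij}$, the determinant is nonzero at these points. Near them, the equations $\sum_j\theta_{ij}u_j$ generate the ideal of $S_b$. Hence these points are transversal zeros too, and (d) holds.
\end{proof}

\begin{step}\label{s4}
Set $\varphi_{L_g}:=e_0g$. For general auxiliary equations, condition {\rm (c)} holds.
\end{step}

\begin{proof}[Proof of Step \ref{s4}]
The bundles $\MO(1;q)$ and $\cK_j^\vee$ are globally generated on $S$. Hence, on the fibre over any point of $\Gamma_\pi$, the auxiliary sections restrict onto the full spaces of multilinear forms. We apply Lemma \ref{l fibre}(2) at each of these finitely many points.
\end{proof}

\begin{step}\label{s5}
If $N_1,N_2,N_3$ are successively chosen large enough, then condition {\rm (e)} holds.
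\end{step}

\begin{proof}[Proof of Step \ref{s5}]
We apply Proposition \ref{p Cayley}(2) to the connected variety $\Pi:=\Pi_\pi$. The classes $H_0,\dots,H_3$ are nef. If $L\in\cL_j$ has level $0$ or is auxiliary, then $L-A_j$ is trivial or equal to $\MO(0;q-1)$. A standard equation $g$ of level $j$ has positive degree on each of $P_1,\dots,P_j$, so $L_g-A_j$ is nef by (\ref{e Lg}).

It remains to show that $\Theta$ is ample. By adjunction,
\begin{align*}
-K_\Pi={}&\MO\bigl(N_2;\ N_3+2h+1-h(h+1)\bigr)+\det E-\sum_{i=0}^r\det\Sym^qE_i\\
&+\sum_{j=1}^3\bigl((\rk\cK_j)H_j+\det\cK_j\bigr).
\end{align*}
The members of the $\cL_j$ other than the $L_g$ contribute $(N_0+n_1+n_2+n_3)\,\MO(0;q-1)$ to the double sum in $\Theta$, and this does not depend on $N_3$. The contribution of the $L_g$ does not depend on $N_1,N_2,N_3$. Therefore
\[
\Theta=\sum_{j=1}^3(N_1-\kappa_j)H_j+\sum_{j=1}^3(N_2-\kappa'_j)\det Q_j+(N_3-\kappa'')\,\MO(0;1),
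\]
where the integers $\kappa_j,\kappa'_j$ are independent of $N_1,N_2,N_3$, and $\kappa''$ is independent of $N_3$. None of them depends on $k$. We choose $N_1,N_2,N_3$ so that all the coefficients are positive. The last two terms then add up to an ample class on $S$, since $S\to\Gr\times B$ is finite. The first term is nef and ample over $S$. Hence $\Theta$ is ample.
\end{proof}

By Steps \ref{s2}--\ref{s5}, the parameter $\pi$ is good.
\end{proof}

\subsection{The deformation family}

\begin{thm}\label{t family}
In the situation of Notation \ref{n data}, assume that there is an admissible line over $\C$. Let $\nu\ge2$ be an integer. Then there is a deformation family $\cF$ of complex Fano manifolds with the following properties.
\begin{enumerate}
\item The general member of $\cF$ hosts $Y_\ell$ for some admissible line $\ell$.
\item If $p\nmid\nu$ and there is an admissible line over $\ol\F_p$, then $\cF$ survives in characteristic $p$.
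\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{p exist}, $\cP^\circ_\C$ is a non-empty open subset of an affine space. Hence the $X_\pi$ with $\pi\in\cP^\circ(\C)$ lie in a single deformation family $\cF$.

We check the hypotheses of Proposition \ref{p complete} for such a $\pi$. The first one holds by (a) and Proposition \ref{p Cayley}(1). For the second, recall that $\dim\bB+4=\rho+6$. The part of $\pi^{-1}(0)\setminus\bA^\circ$ over $\bA_0\setminus\bA_0^\circ$ has codimension at least $\rho+6$ by (\ref{e codim}). Over $\bA_0^\circ$, the base equations cut out a subset of codimension $\rho+1$, and the vanishing of one of the seven blocks adds at least five. So the second hypothesis holds as well.

Consequently, the classifying morphism $\cP^\circ_\C\to\cF$ is smooth, and its image is open. Now (1) follows from Proposition \ref{p host}.

In the situation of (2), Proposition \ref{p exist} gives a point of $\cP^\circ$ over a finite field of characteristic $p$. Choose a local ring $R$ of the ring of integers of a number field with this residue field. Since $\cP$ is an affine space, the point lifts to an $R$-point of $\cP$, which lies in the open subscheme $\cP^\circ$. By Lemma \ref{l open}, we obtain a smooth projective $R$-scheme with Fano fibres whose base change to $\C$ is a member of $\cF$.
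\end{proof}

\section{Proofs of the main theorems}\label{s proofs}

\subsection{Complete intersections over number fields}

\begin{thm}\label{t belyi}
Let $Y\subset\P^n_\C$ be a smooth complete intersection of positive dimension.
\begin{enumerate}
\item Assume that $Y$ can be defined over a number field. Then there is a deformation family $\cF$ whose general member hosts $Y$. Moreover, a Tate twist of the Chow motive of $Y$ is a direct summand of the motive of every member of $\cF$.
\item Assume that the general member $X$ of some deformation family admits a $\C$-linear exact fully faithful functor $D^b(Y)\to D^b(X)$. Then $Y$ can be defined over a number field.
\end{enumerate}
\end{thm}

\begin{proof}
We first prove (1). We may assume that $Y$ has positive codimension $c$. Spreading out the embedding of a $\ol\Q$-model of $Y$ and specialising it, we may also assume that the equations of $Y$ have coefficients in a number field $\Q(\tau)$. Take $m=1$, and let $f_0$ be the homogenised minimal polynomial of $\tau$ with denominators cleared. Write the coefficients of the equations of $Y$ as polynomials in $\tau$, homogenise them to a positive degree, and clear denominators. This gives $f_1,\dots,f_c$. The only line is $\ell=\P^1$. It is admissible, and $Y_\ell$ is the disjoint union of the conjugates of $Y$. By Theorem \ref{t family}, the general member of some family $\cF$ hosts $Y$.

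Let $X$ be any member of $\cF$. By Lemma \ref{l Hilb}, $X$ is a fibre of a smooth projective family over a smooth curve whose geometric generic fibre hosts the base change of $Y$. The two correspondences which exhibit the direct summand are defined over the function field of a finite cover of the curve. Specialisation of cycles is compatible with composition of correspondences \cite[Section 20.3]{Ful98}. Specialising them to $X$, we obtain the last assertion of (1).

We now prove (2). We may take $X=X_0\otimes_{\ol\Q}\C$. The image $\cA$ of $D^b(Y)$ is an admissible subcategory of $D^b(X)$. By \cite[Theorem A]{BOR}, the semiorthogonal decompositions of a fixed length of the base changes of $X_0$ are parametrised by an algebraic space which is \'etale over $\ol\Q$. Hence $\cA$ is defined over $\ol\Q$, and it is stable under every $\sigma\in\Aut(\C/\ol\Q)$. It follows that $D^b(Y^\sigma)\simeq D^b(Y)$ for all such $\sigma$. There are only countably many smooth projective complex varieties with a given derived category, up to isomorphism \cite{AT09}. So the $Y^\sigma$ fall into countably many isomorphism classes.

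We conclude as in \cite{GD06}. Spread out $Y$ to a smooth projective family over a $\ol\Q$-variety $T$ with geometric generic fibre $Y$. The very general fibres over $T(\C)$ are conjugates $Y^\sigma$. Each isomorphism class of fibres is a countable union of constructible subsets of $T(\C)$. Hence the class of some $Y^\sigma$ contains a dense open subset, and therefore a $\ol\Q$-point. Thus $Y^\sigma$ can be defined over $\ol\Q$, and so can $Y$.
\end{proof}

\subsection{Prescribed bad characteristics}

\begin{thm}\label{t primes}
Let $\Sigma$ be a finite set of prime numbers. Then there is a deformation family $\cF$ of complex Fano manifolds with the following properties.
\begin{enumerate}
\item If $p\notin\Sigma$, then $\cF$ survives in characteristic $p$.
\item If $p\in\Sigma$, then no member of $\cF$ has a smooth projective model over a discrete valuation ring $R\subset\C$ of residue characteristic $p$.
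\end{enumerate}
\end{thm}

\begin{proof}
If $\Sigma$ is empty, we take the family of $\P^1$. Otherwise, set $\nu:=\prod_{p\in\Sigma}p$. We use the plane cubics
\[
C_\alpha:\ y^2+xy=x^3+\alpha,
\]
which have discriminant $-\alpha(1+432\alpha)$ and $j$-invariant $-1/(\alpha(1+432\alpha))$. Take $m=n=2$, $c=1$, $f_0:=T_0T_1T_2$, and
\begin{align*}
f_1:={}&(T_1T_2^2+T_2T_0^2+T_0T_1^2)(X_1^2X_2+X_0X_1X_2-X_0^3)\\
&-(T_1^2T_2+T_2^2T_0+\nu T_0^2T_1)X_2^3.
\end{align*}
The form $f_0$ is transversal on $\ell=\{\lambda_0T_0+\lambda_1T_1+\lambda_2T_2=0\}$ if and only if $\lambda_0\lambda_1\lambda_2\ne0$. In this case, restricting $f_1$ to the points $\ell\cap\{T_i=0\}$ gives
\[
Y_\ell=C_{\alpha_0}\amalg C_{\alpha_1}\amalg C_{\alpha_2},\qquad
\alpha_0=-\frac{\lambda_2}{\lambda_1},\quad
\alpha_1=-\frac{\lambda_0}{\lambda_2},\quad
\alpha_2=-\frac{\nu\lambda_1}{\lambda_0}.
\]
In particular,
\begin{equation}\label{e product}
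\alpha_0\alpha_1\alpha_2=-\nu.
\end{equation}
If $\nu$ is invertible in $k$, then each $\alpha_i$ is a non-constant function of $\ell$, so a general line is admissible. Let $\cF$ be the family given by Theorem \ref{t family}. Then (1) holds.

Suppose that (2) fails, and let $\cX\subset\P^N_R$ be a smooth model of a member of $\cF$, where $R$ has residue characteristic $p\mid\nu$. Let $\cH$ be the open subscheme of the Hilbert scheme of $\P^N_\Z$ which parametrises smooth subschemes with the same Hilbert polynomial. Let $\zeta_0\in\cH$ be the image of the closed point of $\Spec R$. Let $\cH'$ be the irreducible component of $\cH_\C$ through $[\cX_\C]$, and let $\eta\in\cH$ be the image of its generic point. Then $\zeta_0$ lies in the closure $\ol{\{\eta\}}$.

A very general point of $\cH'(\C)$ lies over $\eta$, and so it defines an embedding of the residue field $\kappa(\eta)$ in $\C$. By Lemma \ref{l Hilb} and Theorem \ref{t family}(1), the corresponding Fano manifold $X$ hosts $Y_\ell$ for some admissible line $\ell$. Choose a finitely generated extension $K\subset\C$ of $\kappa(\eta)$ which contains the $\alpha_i$ and over which the motivic direct summand is defined. By \cite[Proposition 7.1.7]{EGAII}, there is a discrete valuation ring $R'$ with fraction field $K$ which dominates the local ring of $\ol{\{\eta\}}$ at $\zeta_0$. Its residue characteristic is $p$. The universal family over $\cH$ gives a smooth projective model of $X$ over $R'$.

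Fix a prime $l\ne p$. By smooth and proper base change, the $l$-adic cohomology of $X$ is unramified at $R'$. It contains a Tate twist of the first cohomology of each $C_{\alpha_i}$. By the N\'eron--Ogg--Shafarevich criterion \cite[Section 7.4, Theorem 5]{BLR90}, all three curves have good reduction, so their $j$-invariants lie in $R'$. On the other hand, (\ref{e product}) shows that some $\alpha_i$ has positive valuation. Then
\[
j(C_{\alpha_i})=-\frac1{\alpha_i(1+432\alpha_i)}
\]
has negative valuation. This contradiction proves (2).
\end{proof}

\end{document}
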